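# A short proof of the Mordell conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a curve of genus at least two over a number field has finitely many rational points. We follow the $p$-adic strategy of Lawrence and Venkatesh. A single determinant replaces their analysis of Frobenius centralizers and of semisimplicity. The only monodromy statement then needed is the irreducibility of a tensor product, which follows from a computation in an annulus.

## 1. Introduction

**Theorem (Faltings).** *Let $Y$ be a smooth, projective, geometrically connected curve of genus $g\ge 2$ over a number field $K$. Then $Y(K)$ is finite.*

This is the main theorem of Lawrence and Venkatesh [LV, Theorem 5.4]. Their separate result on hypersurfaces is not treated here.

### Earlier proofs

- Faltings [Fa] used heights of abelian varieties to prove the Tate and Shafarevich conjectures, and then applied Parshin's reduction [P].
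- Vojta [V] used Diophantine approximation. Bombieri [Bo] simplified this to a proof based on heights, the Mordell–Weil theorem, and the lemmas of Siegel and Roth.
- Lawrence and Venkatesh [LV] studied how $p$-adic Galois representations vary in a family over $Y$.
- In 2026, Xie and Yang [XY] deduced Faltings's isogeny theorem from Yuan's equidistribution theorem and Tate's theorem over finite fields. Their appendix with Yap, and Yap's note [Y], extend this to short proofs of the Shafarevich conjecture, and hence of Mordell's. Yap notes that Arakelov–Green functions can replace Yuan's theorem in his argument.

### What is new

The proof below has two new ingredients.

1. **One subrepresentation and one determinant (Lemma 1).** Infinitely many rational points give infinitely many Galois representations with a common nonzero subrepresentation. This alone forces a multilinear relation among periods. It does not matter whether the representations are semisimple.
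2. **An elementary irreducibility statement (Proposition 2).** A multilinear relation is excluded once a tensor product of local systems is irreducible. For twists of the classical Kodaira fibration, we prove this from the eigenvalues of $4g-2$ explicit loops.

This removes the following parts of [LV]:

- the Hurwitz spaces and Prym varieties;
- the Zariski density of monodromy and Goursat's lemma;
- the period domains and Frobenius centralizers;
- generic simplicity and the general position of Lagrangians;
- the theory of friendly places.

The route through [XY, Y] shares with ours a Kodaira–Parshin construction and Faltings's finiteness lemma. It then passes through the isogeny theorem, semisimplicity, finiteness of isogeny classes and of polarizations, and the theorems of Torelli and de Franchis. We use none of these, and no heights or equidistribution.

These are the senses in which the proof is simpler. It still uses the crystalline comparison theorem for $H^1$, so its prerequisites are less elementary than Bombieri's. It gives no height bound and does not prove the Tate or Shafarevich conjecture.

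### Borrowed ideas

The overall strategy, the use of long Frobenius orbits, and the passage between $p$-adic and complex power series come from [LV]. Twisting by torsion characters of an abelian variety, and descending to $\mathbf Q$, follow Lawrence and Sawin [LS]. Lemmas 4 and 5 adapt arguments of Faltings [Fa] and are proved in full. The fibration is due to Kodaira [K] and Atiyah [A]. Twisted arcs are used as in Deligne and Mostow [DM]; see [ST] for related monodromy computations.

## 2. Standard results used

We use the theorems of Hermite–Minkowski, Chebotarev and Kronecker–Weber. We use the basic cohomology theory of curves, including Weil's theorem on the absolute values of Frobenius eigenvalues. We also use the Chevalley–Weil theorem: if $B\to Y$ is a finite étale cover of projective curves over $K$, then all points of $Y(K)$ lift to $B$ over a single finite extension of $K$.

The remaining inputs are three facts of $p$-adic Hodge theory. Let $L$ be a number field unramified at $p$, and let $\sigma$ be the Frobenius automorphism of $\mathbf Q_p^{\rm nr}$. For an embedding $\iota:L\to\overline{\mathbf Q}_p$ put
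$$\iota_i=\sigma^{-i}\circ\iota .$$
Let $E\subset\overline{\mathbf Q}_p$ be finite over $\mathbf Q_p$, and let $U$ be an $E$-linear representation of $\mathrm{Gal}_L$ that is crystalline above $p$. If $\iota$ induces the place $w$, put
$$D_\iota(U)=D_{\rm cris}(U|_{\mathrm{Gal}_{L_w}})\otimes_{L_w\otimes_{\mathbf Q_p}E}\overline{\mathbf Q}_p ,$$
where $L_w$ maps to $\overline{\mathbf Q}_p$ by $\iota$.

**(P1) Formal properties** ([Fo2], [BC, §§8–9]). The space $D_\iota(U)$ is filtered and has dimension $\dim_EU$. Frobenius gives $\overline{\mathbf Q}_p$-linear isomorphisms
$$\varphi:D_\iota(U)\to D_{\iota_1}(U),$$
natural in $U$. Subrepresentations of $U$ are crystalline, and $D_\iota$ is an exact tensor functor to filtered spaces. The induction of $U$ to $\mathrm{Gal}_{\mathbf Q}$ is crystalline at $p$, with filtered space $\bigoplus_\iota D_\iota(U)$. A crystalline character of $\mathrm{Gal}_{\mathbf Q_p}$ whose filtration jumps in degree $d$ is an unramified twist of $\mathrm{cyc}^{-d}$, where $\mathrm{cyc}$ is the cyclotomic character.

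**(P2) Comparison for $H^1$** ([Fo1, §6], [MM]). For a smooth projective curve over $\mathcal O_{L_w}$, the $p$-adic étale $H^1$ of the geometric generic fibre is crystalline. Its $D_{\rm cris}$ is, functorially, $H^1_{\rm dR}$ with the Hodge filtration $F^0\supset F^1\supset F^2=0$ and the crystalline Frobenius of the special fibre.

**(P3) Frobenius is horizontal** ([Be, V.3.6], [BO, §7]). Let $Z\to B$ be a smooth projective family of curves over a smooth $\mathbf Z_p$-curve, and let $b_0\in B(\mathbf Z_p)$. The formal horizontal sections of the Gauss–Manin connection at $b_0$ converge $p$-adically near $b_0$. For $b\in B(\mathbf Z_p)$ near $b_0$, the resulting parallel transport
$$P_b:H^1_{\rm dR}(Z_{b_0}/\mathbf Q_p)\to H^1_{\rm dR}(Z_b/\mathbf Q_p)$$
commutes with crystalline Frobenius.

## 3. A determinant

**Lemma 1.** *Let $V$ and $D$ be vector spaces with $1\le\dim D\le\dim V=r$. Let $(e_i)_{i\in I_0}$ be nonzero vectors of $D$, with $|I_0|\ge r^3$. Then there are a nonempty finite subset $I\subset I_0$ and a nonzero multilinear form $T$ on $(V^\vee)^I$ with the following property. If $h:D\to V$ is linear and injective, and $\lambda_i\in V^\vee$ satisfy $\lambda_i(he_i)=0$ for all $i\in I$, then $T((\lambda_i)_{i\in I})=0$.*

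*Proof.* Choose disjoint subsets $I_1,\dots,I_{r^2}$ of $I_0$ in turn, so that $(e_i)_{i\in I_k}$ is a basis of the span $D_k$ of the vectors not used earlier. Each step uses at most $r$ vectors, so every $D_k$ is nonzero. The chain $D_1\supset D_2\supset\cdots$ has at most $r$ distinct members. Hence $r$ of the $D_k$ equal one space $D'$. Let $I$ be the union of the corresponding $r$ index sets.

Since $|I|=\dim(V^\vee\otimes D')$, we can define $T((\lambda_i))$ as the determinant of the vectors $\lambda_i\otimes e_i$ in a fixed basis of $V^\vee\otimes D'$. This is multilinear. It is nonzero when $\lambda_i$ is the $j$-th basis vector of $V^\vee$ for all $i$ in the $j$-th index set.

If $h$ is as stated, then $\lambda\otimes e\mapsto\lambda(he)$ is a nonzero linear form on $V^\vee\otimes D'$ that kills every $\lambda_i\otimes e_i$. So the determinant vanishes. ∎

## 4. The Kodaira fibration and its twists

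### The family

Work first over $\overline K$. Let $C\to Y$ be a connected étale double cover, with involution $\tau$. Put
$$r=2\,\mathrm{genus}(C)=4g-2.$$
Embed $C$ in its Jacobian $J$, and let $C_m\to C$ be the pullback of multiplication by $m$ on $J$. It is a connected étale Galois cover with group $J[m]=H_1(C,\mathbf Z/m)$.

Put $B=C_2$, with covering map $f:B\to C$. Let $\Delta\subset C\times B$ be the union of the graphs of $f$ and $\tau f$. These graphs are disjoint.

The class of $\Delta$ in $H^2(C\times B,\mathbf Z/2)$ vanishes. Indeed, two of its Künneth components are the even degrees of $\Delta$ over $B$ and over $C$. The third is the map $f^*+f^*\tau^*$ on $H^1(C,\mathbf Z/2)$, and $f^*=0$ there by the definition of $B$.

By the Kummer sequence, $\mathcal O(\Delta)$ is a square. So there is a double cover
$$X\to C\times B$$
branched along $\Delta$. The map $X\to B$ is smooth and projective. Its fibre $X_b$ is a double cover of $C$ branched at $f(b)$ and $\tau f(b)$.

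### Loops

For the rest of this section we work over $\mathbf C$. Every connected double cover of $Y$ is obtained by cutting and regluing along a nonseparating simple closed curve. So all such covers have the same topological type [FM, §1.3 and Proposition 6.2], and we may use the following model of $(C,\tau)$.

Start with the torus $\mathbf R^2/\mathbf Z^2$, with $\tau$ the translation by $(\frac12,\frac12)$. Attach $g-1$ handles inside the open square $(0,\frac12)^2$, and attach their translates inside $(\frac12,1)^2$. Put $y=(0,0)$, which is a corner of both squares.

Let $\Gamma$ consist of the following $r$ simple loops based at $y$:

- the two *axes* $(\mathbf R/\mathbf Z)\times\{0\}$ and $\{0\}\times(\mathbf R/\mathbf Z)$;
- the *handle loops*, namely a standard pair for each handle, lying (apart from $y$) inside the square that carries that handle.

These loops meet only at $y$. Their complement is an open disc containing $\tau y$, and their classes form a basis of $H_1(C,\mathbf Z)$. They have three further properties.

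**(a)** Each $\gamma\in\Gamma$ is disjoint from $\tau\gamma$.

**(b)** Suppose one of $\alpha,\gamma$ is an axis and the other is a handle loop. Then $\alpha$ is disjoint from $\tau\gamma$. Also, both ends of $\alpha$ lie on the same side of $\gamma$, because both ends of a handle loop lie in one quadrant at $y$.

**(c)** If $\gamma$ is a handle loop, then $[\gamma]\ne[\tau\gamma]$. Indeed, its partner crosses $\gamma$ once and misses $\tau\gamma$.

### Twisted cohomology

Let $\ell$ be an odd prime and $\chi:H_1(C,\mathbf Z)\to\mu_\ell$ a character. On $(C\times B)\setminus\Delta$, let $\mathcal L_\chi$ be the sign local system of the double cover $X$, tensored with the pullback of $\chi$. It has rank one and monodromy $-1$ around $\Delta$. Moreover:

$(*)$ The monodromy of $\mathcal L_\chi$ along any loop is $\pm\chi(\delta)$, where $\delta$ is the projection of the loop to $C$.

Choose a base point of $B$ above $y$, and put
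$$C^\circ=C\setminus\{y,\tau y\},\qquad H(\chi)=H^1(C^\circ,\mathcal L_\chi).$$
This is a representation of $\pi_1(B)$.

A nontrivial rank one local system on a circle has no cohomology. Applied at the punctures, this gives $H^1_c=H^1$ on $C^\circ$. Poincaré duality therefore identifies the representations $H(\chi)^\vee$ and $H(\chi^{-1})$.

Poincaré duality also identifies $H(\chi)$ with the Borel–Moore homology $H_1^{\rm BM}(C^\circ,\mathcal L_\chi)$. For $\gamma\in\Gamma$, the open arc $\gamma\setminus\{y\}$, with a nonzero flat section along it, defines a class $a_\gamma\in H(\chi)$. The complement of these arcs in $C^\circ$ is a punctured disc with monodromy $-1$, so its Borel–Moore homology vanishes. Hence **the $a_\gamma$ form a basis of $H(\chi)$**, and $\dim H(\chi)=r$.

For $\gamma\in\Gamma$, let $S_\gamma=\{0,[\gamma],[\tau\gamma]\}\subset H_1(C,\mathbf Z)$. This set has two or three elements. Call a finite family of characters $(\chi_i)_{i\in I}$ *independent* if, for every $\gamma\in\Gamma$, the map
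$$S_\gamma^I\to\mu_\ell,\qquad(\delta_i)\mapsto\prod_i\chi_i(\delta_i)$$
is injective. Independence is preserved by passing to a subfamily and by inverting all the characters.

**Proposition 2.** *If $(\chi_i)_{i\in I}$ is independent, then $\bigotimes_{i\in I}H(\chi_i)$ is an irreducible representation of $\pi_1(B)$.*

*Proof.* The group of the cover $B\to C$ has exponent $2$, so $\gamma^2$ lifts to a loop in $B$ for every $\gamma\in\Gamma$. Let $R_\gamma$ be the monodromy along the lift of $\gamma^4$.

In Steps 1–3, $\chi$ is one of the $\chi_i$ or its inverse, and coefficients are in $\mathcal L_\chi$. Since $\chi$ is injective on each $S_\gamma$ and $\ell$ is odd, neither $\chi(\gamma)$ nor $\chi(\tau\gamma)$ is $\pm1$.

*Step 1: the eigenvalues of $R_\gamma$.* By (a), there is a thin open annulus $A$ with core $\gamma$ such that $\overline A$ and $\tau\overline A$ are disjoint. By $(*)$, the four boundary circles have nontrivial monodromy. So by Mayer–Vietoris, restriction gives an isomorphism
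$$H(\chi)\cong H^1(A\setminus y)\oplus H^1(\tau A\setminus\tau y)\oplus H^1\big(C\setminus(\overline A\cup\tau\overline A)\big).\tag{1}$$
The first summand has dimension one, by the Euler characteristic. It is spanned by $a_\gamma$, which restricts to zero in the other two.

As we travel along the lift of $\gamma^2$, the punctures run twice around the cores of $A$ and $\tau A$. So monodromy preserves (1). To compute it, rotate each annulus along with its puncture and keep the third piece fixed.

Each piece returns to itself by the identity map. On each connected component, the local system is multiplied by its monodromy along the trajectory of a point. By $(*)$, these factors are $\pm\chi(\gamma)^2$, $\pm\chi(\tau\gamma)^2$ and $\pm1$. Squaring, we find that $R_\gamma$ acts on the three summands of (1) by the scalars
$$\chi(\gamma)^4,\qquad\chi(\tau\gamma)^4,\qquad1.\tag{2}$$

*Step 2: each $a_\gamma$ generates $H(\chi)$.* Let $\alpha,\gamma$ be as in (b). If $A$ is thin enough, $\alpha$ misses $\tau\overline A$ and meets $\overline A$ in two segments. These run from $y$ to the same boundary circle and cut off a triangle.

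Either segment generates $H_1^{\rm BM}(A\setminus y)$, because its complement is an open annulus with nontrivial monodromy. Orient both segments away from $y$, and give them flat sections that agree across the triangle. They then define the same generator $s$.

The arc $\alpha$ leaves along one segment and returns along the other. Up to a nonzero scalar, the restriction of $a_\alpha$ to $A\setminus y$ is therefore $(1-c)s$, where $c$ is the monodromy along $\alpha$ pushed off $y$ across the triangle. By $(*)$, $c=\pm\chi(\alpha)\ne1$.

So $a_\alpha$ has nonzero first component and zero second component in (1). By (2),
$$(R_\gamma-1)a_\alpha\in\mathbf C^\times a_\gamma .$$
We can thus pass from any axis to any handle loop, and from any handle loop to any axis. Handle loops exist because $g\ge2$. Hence a subspace that is stable under all the $R_\gamma$ and contains one basis vector contains them all.

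*Step 3: $H(\chi)$ is irreducible under the $R_\gamma$.* Let $H'$ be a stable subspace, and fix a handle loop $\gamma$. By (c) and (2), $\chi(\gamma)^4$ is a simple eigenvalue of $R_\gamma$, with eigenvector $a_\gamma$. If it occurs in $H'$, then $H'=H(\chi)$ by Step 2.

Otherwise it occurs in $H(\chi)/H'$. Then $\chi(\gamma)^{-4}$ occurs in the annihilator of $H'$ in $H(\chi^{-1})$. By the same argument that annihilator is everything, so $H'=0$.

*Step 4: the tensor product.* Fix $\gamma$. By (2), $\bigotimes H(\chi_i)$ is a direct sum of tensor products of eigenspaces, indexed by $(\delta_i)\in S_\gamma^I$. On these summands $R_\gamma$ acts by $\prod\chi_i(\delta_i)^4$. By independence, these scalars are distinct.

The operator that acts by $R_\gamma$ on the $i$-th factor and by the identity on the others is scalar on each summand. By Lagrange interpolation, it is a polynomial in $R_\gamma$.

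So a $\pi_1(B)$-stable subspace is stable under every $R_\gamma$ acting on any single factor. By Step 3 and Burnside's theorem, these operators generate the full algebra $\bigotimes\mathrm{End}\,H(\chi_i)$. The subspace is therefore zero or everything. ∎

## 5. Choosing the twist

**Assume from now on that $Y(K)$ is infinite.** Enlarge $K$ so that $C,\tau,B,X$, the maps between them, and the embedding $C\to J$ are defined over $K$. By Chevalley–Weil, after a further enlargement $B(K)$ is infinite.

Choose an even integer $n$, divisible by the discriminant of $K$, such that all these data extend over $\mathcal O_K[1/n]$. We require that $C$, $B$ and $X\to B$ remain smooth and projective, and that $J$ extends to an abelian scheme.

Fix a prime $p\nmid n$ that splits completely in $K$. Fix a field isomorphism $\overline{\mathbf Q}_p\cong\mathbf C$ and use it to identify the two fields. Each of the finitely many embeddings $K\to\mathbf Q_p\subset\mathbf C$ makes $C$ a Riemann surface. On each of these surfaces, fix a set of loops $\Gamma$ as in §4.

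For a prime $\ell\nmid np$ put
$$L=K(J[\ell]),\qquad G=J[\ell](L).$$
The field $L$ is unramified outside $n\ell$. For an embedding $\iota:L\to\mathbf C$, a subscript $\iota$ denotes base change. The embedding identifies $G$ with $J_\iota[\ell]=H_1(C_\iota,\mathbf Z/\ell)$. So a character $\chi:G\to\mu_\ell(\mathbf C)$ gives a character $\chi_\iota=\chi\circ\iota^{-1}$ of $H_1(C_\iota,\mathbf Z)$.

Since $\iota(K)\subset\mathbf Q_p$, all the $\iota_i$ agree on $K$. Thus the characters $\chi_{\iota_i}$ live on the same surface $C_\iota$, and
$$\chi_{\iota_i}=\chi_\iota\circ\sigma^i\quad\text{on }J_\iota[\ell].\tag{3}$$

Put $M=4r^3$. Call $\iota$ *good* for $\chi$ if the family $(\chi_{\iota_i})_{0\le i<M}$ is independent.

**Lemma 3.** *For all large $\ell$, there is a character $\chi$ of $G$ for which at least three quarters of the embeddings $\iota$ are good.*

*Proof.* The action of $\sigma$ on $J_\iota[\ell]$ is that of the Frobenius endomorphism $\pi$ of the reduction of $J_\iota$ modulo $p$. This reduction depends only on $\iota|_K$.

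Let $Q$ be a nonzero polynomial of degree less than $M$, with coefficients in $\{0,\pm1,\pm2\}$. Since $d\pi=0$, the endomorphism $Q(\pi)$ is a power of $\pi$ times an endomorphism with differential $\pm1$ or $\pm2$. As $p$ is odd, $Q(\pi)$ is an isogeny.

Take $\ell$ prime to the degrees of these finitely many isogenies, so that every $Q(\sigma)$ is invertible on $J_\iota[\ell]$. Take it also so large that $\ell>4r\cdot9^M$ and that each $S_\gamma$ injects into $H_1(C_\iota,\mathbf Z/\ell)$.

We claim that the map
$$S_\gamma^M\to H_1(C_\iota,\mathbf Z/\ell),\qquad(\delta_i)\mapsto\sum_{i=0}^{M-1}\sigma^i\delta_i$$
is injective. Suppose $(\delta_i)$ and $(\delta_i')$ have the same image. Write $\delta_i-\delta_i'=u_i[\gamma]+v_i[\tau\gamma]$ with $u_i,v_i\in\{0,\pm1\}$. Since $\tau$ is defined over $K$, it commutes with $\sigma$. Applying $1\pm\tau$ gives
$$\Big(\sum_i(u_i\pm v_i)\sigma^i\Big)\big([\gamma]\pm[\tau\gamma]\big)=0 .$$
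For each sign, either the polynomial is zero or $[\gamma]\pm[\tau\gamma]$ is zero modulo $\ell$. In both cases $(1\pm\tau)(\delta_i-\delta_i')=0$ modulo $\ell$ for every $i$. Adding the two signs gives $\delta_i=\delta_i'$, which proves the claim.

By (3) and the claim, $\iota$ is good unless $\chi_\iota$ kills one of at most $r\cdot9^M$ specified nonzero elements. Each nonzero element is killed by a proportion $1/\ell$ of all characters. So each $\iota$ is good for at least three quarters of the characters. Averaging over $\iota$ gives the lemma. ∎

Fix such $\ell$ and $\chi$, and put
$$Z=X\times_CC_\ell .$$
This is a smooth projective family of curves over $B$, defined over $\mathcal O_K[1/n\ell]$. Over $\mathcal O_L[1/n\ell]$, the group $\{\pm1\}\times G$ acts on it. Let $\psi=\mathrm{sign}\otimes\chi$ and $E=\mathbf Q_p(\mu_\ell)$.

For $b\in B(K)$, let $\rho_b$ be the $\psi$-eigenspace of $H^1_{\text{ét}}(Z_{b,\overline K},E)$. It is a representation of $\mathrm{Gal}_L$. Since $B$ is proper, $b$ is an integral point. So $\rho_b$ is unramified outside $n\ell p$ and crystalline above $p$.

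After base change by $\iota$, the $\psi$-eigenspaces of the Betti cohomology of the fibres form the local system $H(\chi_\iota)$ of §4. This follows by decomposing the direct image of the constant sheaf under $Z\to C\times B$. In particular $\dim\rho_b=r$. (The opposite convention for deck transformations inverts all the $\chi_\iota$ at once, which does not affect independence.)

## 6. A common subrepresentation

**Lemma 4.** *There are an infinite set $\Sigma\subset B(K)$ and a nonzero representation $W$ of $\mathrm{Gal}_L$ that embeds in $\rho_b$ for every $b\in\Sigma$.*

*Proof.* For $b,b'\in B(K)$, let $\mathcal R$ be the $\mathcal O_E$-span of the image of $\mathrm{Gal}_L$ in $\mathrm{End}_E(\rho_b)\times\mathrm{End}_E(\rho_{b'})$. It is an $\mathcal O_E$-algebra, free of rank at most $2r^2$. So the homomorphism $\mathrm{Gal}_L\to(\mathcal R/p\mathcal R)^\times$ cuts out an extension of bounded degree, unramified outside $n\ell p$.

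By Hermite–Minkowski, all these extensions lie in one finite Galois extension $L'/L$, unramified outside $n\ell p$. By Chebotarev, there is a finite set $\mathcal P$ of primes of $L$, not dividing $n\ell p$, whose Frobenius classes cover $\mathrm{Gal}(L'/L)$.

By Nakayama's lemma, the Frobenius elements above $\mathcal P$ span $\mathcal R$. So if $\rho_b$ and $\rho_{b'}$ have the same traces at $\mathcal P$, they have the same character, and hence the same semisimplification.

The traces at $\mathcal P$ depend only on the reductions of $b$ at these primes, so they take finitely many values. Therefore only finitely many irreducible representations occur as constituents of the $\rho_b$. Each $\rho_b$ has an irreducible subrepresentation, and the pigeonhole principle finishes the proof. ∎

Call an embedding $\iota$ *marked* if $F^1D_\iota(W)\ne0$.

**Lemma 5.** *At least half of the embeddings of $L$ are marked.*

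*Proof.* Let $U$ be the induction of $W$ to $\mathrm{Gal}_{\mathbf Q}$, and put $d=\sum_\iota\dim F^1D_\iota(W)$. By (P1) and (P2), the filtration on each $D_\iota(W)$ jumps only in degrees $0$ and $1$. So the filtration attached to $\det U$ jumps in degree $d$.

Hence the character $\eta=\det U\cdot\mathrm{cyc}^d$ is unramified at $p$, and so is unramified outside $n\ell$. By Kronecker–Weber it factors through $\prod_{q\mid n\ell}\mathbf Z_q^\times$. This group has an open subgroup of pro-order prime to $p$, while $\mathcal O_E^\times$ has an open pro-$p$ subgroup. Thus $\eta$ has finite order.

Take a geometric Frobenius element at a prime $q\nmid n\ell p$. By Weil's theorem its eigenvalues on $U$ have absolute value $q^{1/2}$, and $\mathrm{cyc}$ takes the value $q^{-1}$ on it. Since $|\eta|=1$, we get
$$d=\tfrac12\dim U=\tfrac12[L:\mathbf Q]\dim W .$$
Each marked embedding contributes at most $\dim W$ to $d$, and the others contribute nothing. ∎

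## 7. Proof of the theorem

**Choice of embedding.** For each $\iota$, count the indices $0\le i<M$ for which $\iota_i$ is marked. Each map $\iota\mapsto\iota_i$ permutes the embeddings, so by Lemma 5 the average count is at least $M/2$. By Lemma 3, the embeddings that are not good contribute at most $M/4$ to this average. So there is a good $\iota$ for which
$$I_0=\{\,0\le i<M:\ \iota_i\text{ is marked}\,\}$$
has at least $M/4=r^3$ elements. Fix this $\iota$.

Put $D=D_\iota(W)$. For each $i\in I_0$, choose a nonzero $e_i\in D$ with
$$\varphi^ie_i\in F^1D_{\iota_i}(W).$$

**The de Rham bundles.** Through $\iota|_K$, regard $Z\to B$ as a family over $\mathbf Z_p$. The infinite set $\Sigma$ has an accumulation point $b_0$ in the compact space $B(\mathbf Q_p)=B(\mathbf Z_p)$.

Extend scalars to $\overline{\mathbf Q}_p=\mathbf C$. Let $\mathcal V_i$ be the $\psi$-eigenbundle of $H^1_{\rm dR}(Z/B)$, where $G$ acts through $\iota_i$. It is stable under the Gauss–Manin connection, and its complex monodromy representation is $H(\chi_{\iota_i})$.

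By (P2), for $b\in\Sigma$ we have $D_{\iota_i}(\rho_b)=\mathcal V_{i,b}$ as filtered spaces. The maps $\varphi$ of (P1) are induced by the crystalline Frobenius of $H^1_{\rm dR}(Z_b/\mathbf Q_p)$. Put $V=\mathcal V_{0,b_0}$. Applying (P3) at a point of $\Sigma$ near $b_0$ shows that $\varphi^i$ maps $V$ isomorphically onto $\mathcal V_{i,b_0}$.

The fibre of $\mathcal V_i/F^1\mathcal V_i$ at $b$ is $H^1(C,N)$, where $N$ is the $\psi$-eigensheaf of the direct image of $\mathcal O_{Z_b}$. This line bundle has degree $-1$, because $X_b\to C$ has two branch points and the twist by $\chi$ has degree $0$. By Riemann–Roch, $H^1(C,N)\ne0$.

So, on a Zariski neighbourhood of $b_0$, we can choose an algebraic section $\lambda_i$ of $\mathcal V_i^\vee$ that kills $F^1\mathcal V_i$ and has $\lambda_i(b_0)\ne0$.

**A multilinear relation.** Let $b\in\Sigma$ be near $b_0$, and let $j_b:W\to\rho_b$ be an embedding. The map
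$$h_b=P_b^{-1}\circ D_\iota(j_b):D\to V$$
is injective. Frobenius commutes with $P_b$ and with the maps induced by $j_b$. Hence, for every $i\in I_0$,
$$P_b\,\varphi^i\,h_b\,e_i=D_{\iota_i}(j_b)(\varphi^ie_i)\in F^1\mathcal V_{i,b}.$$
So the linear form $\lambda_i(b)\circ P_b\circ\varphi^i\in V^\vee$ kills $h_be_i$.

Apply Lemma 1 to the vectors $e_i$. It gives a set $I\subset I_0$ and a nonzero tensor $T\in V^{\otimes I}$, both independent of $b$. Put
$$\mathcal V=\bigotimes_{i\in I}\mathcal V_i,\qquad\lambda=\bigotimes_{i\in I}\lambda_i,\qquad T_0=\Big(\bigotimes_{i\in I}\varphi^i\Big)T\in\mathcal V_{b_0}.$$
Then $T_0\ne0$ and $\lambda(b_0)\ne0$. The conclusion of Lemma 1 reads
$$\langle\lambda(b),P_bT_0\rangle=0\qquad\text{for all }b\in\Sigma\text{ near }b_0.\tag{4}$$

**The contradiction.** Let $t$ be a local parameter at $b_0$, defined over $\mathbf Q_p$. Let $T(t)$ be the unique formal horizontal section of $\mathcal V$ with $T(0)=T_0$.

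The power series $\langle\lambda,T(t)\rangle$ has coefficients in a finite extension of $\mathbf Q_p$, and by (P3) it converges near $0$. By (4), its zeros accumulate at $0$. So it is the zero power series.

Now read the same formal identity over $\mathbf C$. The series $T(t)$ solves a linear differential equation with holomorphic coefficients, so it converges near $b_0$ to a flat section of $\mathcal V$. This section is killed by $\lambda$.

Since $\lambda$ is a single-valued meromorphic section on $B(\mathbf C)$, it also kills every analytic continuation of this flat section. Thus $\lambda(b_0)$ kills the whole monodromy orbit of $T_0$.

But $\iota$ is good, so $(\chi_{\iota_i})_{i\in I}$ is independent. By Proposition 2, the orbit of the nonzero vector $T_0$ spans $\mathcal V_{b_0}$. Hence $\lambda(b_0)=0$, a contradiction. Therefore $Y(K)$ is finite. ∎
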